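\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rot}{\mathsf{R}}
\newcommand{\Am}{\mathsf{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
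\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ee}{E_{\mathrm e}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title{Fully localised patterns on the free surface of a ferrofluid:\\ spots and hexagon patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the three-dimensional ferrohydrostatic equations have solutions which decay to the flat state in every horizontal direction. The magnetisation law may be nonlinear and the depth finite or infinite; the only nondegeneracy condition is that one explicit coefficient is nonzero. At each small distance $\eps$ below the Rosensweig threshold we obtain an axisymmetric spot of height $O(\eps^{1/2})$, a hexagon patch of height $O(\eps)$, and further patches with $6n$-fold dihedral symmetry, together with their leading-order profiles. The proof is a variational reduction to wavevectors near the critical circle, followed by an analysis of resonant triads. It also shows that hexagon patches bifurcate from the trivial state of the planar Swift--Hohenberg equation.
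\end{abstract}

\section{Introduction}

\subsubsection*{Ferrofluids}

A flat layer of ferrofluid gives way to an array of peaks when a vertical magnetic field exceeds a threshold (Cowley \& Rosensweig \cite{CR}). Below the threshold, experiments have produced isolated axisymmetric spikes (Richter \& Barashenkov \cite{RB}) and finite patches of hexagons (Lloyd \emph{et al.}\ \cite{LGRR}). Both are \emph{fully localised}: the surface becomes flat in all horizontal directions.

\subsubsection*{Existence theory for ferrofluids}

Groves, Lloyd \& Stylianou \cite{GLS} used spatial dynamics to construct surfaces which decay in one horizontal direction and are constant in the other. Their theorem allows a nonlinear magnetisation law, but requires finite depth and sign conditions on two normal-form coefficients. For a deep fluid with constant relative permeability $\mu$ these conditions exclude all $\mu$ below about $3.5$. Groves \& Horn \cite{GH} constructed doubly periodic surfaces for nonlinear laws. Hill, Lloyd \& Turner \cite{HLT} derived axisymmetric spots and rings for a linear law and finite depth; their analysis is formal, and they leave a proof to future work. We know of no existence proof for a fully localised solution.

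\subsubsection*{Localised planar patterns}

More is known for the Swift--Hohenberg equation
\begin{equation}\label{SH}
(1+\Delta)^2U+\eps U=\nu U^2-U^3,\qquad x\in\R^2
\end{equation}
(see the survey \cite{BHL}). Axisymmetric solutions near onset were found by Lloyd \& Sandstede \cite{LS} and McCalla \& Sandstede \cite{MS}. Hexagon patches were computed by Lloyd \emph{et al.}\ \cite{LSAC}, and have been described near onset by truncated angular expansions \cite{HBL} and by formal radial amplitude equations \cite{HL}. Computer-assisted proofs give non-radial solutions at particular parameter values \cite{CLN,BC} and along a compact branch away from onset \cite{XWX}. Hill, Lloyd \& Turner \cite{HLT2} obtain bifurcating branches after adding a spatial heterogeneity, and describe the emergence of fully localised patterns from a Turing instability as a key open problem.

\subsubsection*{The present contribution}

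We study the ferrohydrostatic equations \eqref{P1}--\eqref{P4} below. Here $x\in\R^2$ is the horizontal coordinate, $\eta(x)$ the surface elevation, $d\in(0,\infty]$ the depth and $\gamma$ the bifurcation parameter. The relative permeability $\mu$ is a smooth function of the field strength near $1$, and $\mu_1,\dot\mu_1,\ddot\mu_1$ denote its value and derivatives there. We assume throughout that
\begin{equation}\label{hyp}
\mu_1>1,\qquad b:=\mu_1+\dot\mu_1>0,\qquad d>\frac{\mu_1+1}{\mu_1(\mu_1-1)^2};
\end{equation}
the last inequality is the condition for the instability to occur. The linearised problem at wavenumber $r$ has symbol $\gamma+r^2-\Lambda(r)$, where
\[
\Lambda(r)=\frac{\mu_1(\mu_1-1)^2r}{m\coth(mrd)+\mu_1\coth(rd)},\qquad m=\sqrt{\mu_1/b}.
\]
(Formulae involving $d$ are read as limits when $d=\infty$.) The threshold $\gamma_0=\max(\Lambda(r)-r^2)$ is attained at a single wavenumber $q>0$, and we write
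\[
g(r)=\gamma_0+r^2-\Lambda(r),\qquad \ell=\sqrt{g''(q)/2},\qquad \gamma=\gamma_0+\eps,\qquad \delta=\sqrt\eps/\ell .
\]
The quadratic interaction of three critical modes is measured by a number $\kappa$, given explicitly in \eqref{kappa}.

Fix an integer $N\ge4$. We call a classical solution \emph{fully localised} if $\eta\in H^{N+1}(\R^2)$ and the perturbation of the magnetic field lies in $H^N$ in each fluid. Let $\Rot_\theta$ be rotation through $\theta$, and let $D_{6n}$ be the group generated by $\Rot_{\pi/3n}$ and $x_2\mapsto-x_2$. The patches are modelled on the amplitude equation
\begin{equation}\label{amp}
A-A_{X_1X_1}=A(\Rot_{\pi/3}X)\,A(\Rot_{-\pi/3}X),\qquad X\in\R^2 .
\end{equation}
A \emph{ground state} is a solution which minimises $\int(|A|^2+|A_{X_1}|^2)$ among all nonzero solutions satisfying $A(-X)=\overline{A(X)}$ and $A(X_1,-X_2)=A(X)$. We prove that ground states exist, are continuous and vanish at infinity, and that $A(0)=\max|A|$ lies between two positive constants.

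\begin{theorem}\label{main}
Suppose that \eqref{hyp} holds and $\kappa\ne0$.
\begin{itemize}
\item[(i)] (Spots) For each sufficiently small $\eps>0$ there is an axisymmetric fully localised solution of \eqref{P1}--\eqref{P4} with
\[
\eta(x)=\frac{\sqrt3\,q\ell}{2\kappa}\,\eps^{1/2}J_0(q|x|)+o(\eps^{1/2}).
\]
\item[(ii)] (Patches) Let $n\ge1$. For each sufficiently small $\eps>0$ there is a fully localised solution which is $D_{6n}$-invariant and not axisymmetric, with
\[
\eta(x)=\frac{\eps}{2\kappa}\sum_{j=0}^{6n-1}A_\eps(\delta\Rot_{-\theta_j}x)\,\ee^{\ii q e_j\cdot x}+o(\eps),
\qquad \theta_j=\frac{j\pi}{3n},\quad e_j=(\cos\theta_j,\sin\theta_j),
\]
where $A_\eps$ is a ground state of \eqref{amp}.
\end{itemize}
The error estimates are uniform in $x\in\R^2$. The number of these solutions which are distinct modulo Euclidean motions tends to infinity as $\eps\to0$.
\end{theorem}

The case $n=1$ is a hexagon patch of width $O(\eps^{-1/2})$, and for $n\geq2$ one sees $n$ rotated patches superposed. Compared with \cite{GLS}, localisation holds in both horizontal directions, infinite depth is allowed, and the sign conditions are replaced by $\kappa\neq0$. This condition fails for exactly one value of $\ddot\mu_1$ when $d,\mu_1,\dot\mu_1$ are given, and it holds for every constant $\mu>1$ at infinite depth. The theorem also holds for \eqref{SH} (Corollary \ref{SHcor}), where part (ii) is the new statement. We do not treat $\kappa=0$, stability or rates of decay, and the one-dimensional solutions of \cite{GLS} are not among those constructed here.

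The variational principle in Section \ref{problem} is a rearrangement of the one in \cite{GLS}. Reducing to band-limited functions and then minimising over a natural constraint is a strategy developed for water waves by Buffoni, Groves \& Wahl\'en \cite{BGW}. Lenzmann \& Weth \cite{LW} showed, for the biharmonic Schr\"odinger equation, that concentration on small arcs of a critical circle can make ground states non-radial. Equation \eqref{amp} is a symmetric form of the quadratic part of the classical hexagon amplitude equations (see \cite{CH}). In studying it we use concentration-compactness arguments in the manner of Lions \cite{Lions} and Brezis \& Lieb \cite{BL}, and the replacement of a Fourier transform by its modulus (compare \cite{LSok}). The new steps are the existence and compactness of its ground states, and the proof that they persist although the critical set is a whole circle and no nondegeneracy is known.

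Each of Sections \ref{form}--\ref{bif} opens with the calculations or an outline, and the proofs follow.

\section{The ferrohydrostatic problem}\label{problem}

The ferrofluid occupies $\{-d<y<\eta(x)\}$ and a non-magnetisable fluid occupies $\{\eta(x)<y<d\}$. We use the dimensionless variables of \cite{GLS,GH}, in which
\[
\frac1d=\frac{\sigma}{\mu_0H^2D},\qquad \gamma=\frac{(\rho-\rho')\sigma g_0}{\mu_0^2H^4}.
\]
Here $\sigma$ is the surface tension, $\mu_0$ the vacuum permeability, $H$ the applied field strength, $D$ the physical depth, $\rho-\rho'$ the density difference and $g_0$ the gravitational acceleration. Put $M(s)=\int_0^st\mu(t)\,\dd t$. The magnetic potentials $\phi$ (below) and $\phi'$ (above) satisfy
\begin{gather}
\nabla\cdot(\mu(|\nabla\phi|)\nabla\phi)=0,\qquad \Delta\phi'=0,\label{P1}\\
\mu(|\nabla\phi|)\phi_y\big|_{y=-d}=\mu_1,\qquad \phi'_y\big|_{y=d}=\mu_1.\label{P2}
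\end{gather}
On $y=\eta(x)$, with $\mathbf n=(-\nabla\eta,1)$, we require
\begin{gather}
\phi=\phi',\qquad \mu(|\nabla\phi|)\nabla\phi\cdot\mathbf n=\nabla\phi'\cdot\mathbf n,\label{P3}\\
\begin{split}
M(|\nabla\phi|)-\tfrac12|\nabla\phi'|^2+(\phi'_y-\phi_y)\nabla\phi'\cdot\mathbf n-\gamma\eta
+\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}&\\
=M(1)+\mu_1(\tfrac12\mu_1-1).&
\end{split}\label{P4}
\end{gather}
The flat state is $(\eta,\phi,\phi')=(0,y,\mu_1y)$. When $d=\infty$, condition \eqref{P2} is replaced by convergence of the fields to those of the flat state as $|y|\to\infty$.

Define $\psi=\phi-y$ below the interface and $\psi=\phi'-\mu_1y$ above it. Let $[\psi]$ be the lower trace of $\psi$ minus the upper trace. For $p=(p_{\mathrm h},p_3)\in\R^2\times\R$ let $F(p)$ equal
\[
F_-(p)=M(|(p_{\mathrm h},1+p_3)|)-M(1)-\mu_1p_3\qquad\text{or}\qquad F_+(p)=\tfrac12|p|^2
\]
in the lower and upper fluid respectively. Consider
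\begin{equation}\label{energy}
\cE=\int_{\R^2}\Big(\frac\gamma2\eta^2+\sqrt{1+|\nabla\eta|^2}-1\Big)\dd x-\int_{\R^2}\int_{-d}^dF(\nabla\psi)\,\dd y\,\dd x,
\qquad [\psi]=(\mu_1-1)\eta .
\end{equation}
The constraint is the first equation in \eqref{P3}. Variations which fix $\eta$ give \eqref{P1}, \eqref{P2} and the second equation in \eqref{P3}. A general variation $(\eta_1,\psi_1)$ satisfies $[\psi_1]=(\phi'_y-\phi_y)\eta_1$, and therefore gives
\[
F_-(\nabla\psi)-F_+(\nabla\psi)+(\phi'_y-\phi_y)(\nabla\phi'\cdot\mathbf n-\mu_1)-\gamma\eta+\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}=0
\]
on the interface. This is \eqref{P4}. It thus suffices to find regular critical points of $\cE$.

\section{Variational formulation}\label{form}

\subsection{Formulation in a fixed domain}

Fix $\vartheta\in C_c^\infty(-d,d)$ equal to $1$ near $0$, and put
\[
\tilde\eta(x,y)=\vartheta(y)\eta(x),\qquad \chi(x,y)=\psi(x,y+\tilde\eta(x,y)).
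\]
For small $\|\eta\|_\infty$ the function $\chi$ is defined on $\Sigma=\Sigma_-\cup\Sigma_+$, where $\Sigma_-=\R^2\times(-d,0)$ and $\Sigma_+=\R^2\times(0,d)$. The second integral in \eqref{energy} becomes
\[
\int_\Sigma(1+\tilde\eta_y)\,F\Big(\nabla\chi-\frac{\chi_y}{1+\tilde\eta_y}\nabla\tilde\eta\Big),
\]
and the constraint is the linear condition $[\chi]=(\mu_1-1)\eta$ at $y=0$.

For $U=(\eta,\chi)$ let $\cD U=(\eta,\nabla\eta;\nabla\tilde\eta,\nabla\chi)$. Its first two entries are functions on $\R^2$ and its last two are functions on $\Sigma$; an unadorned integral denotes the sum of integrals over these two sets. Taylor expansion gives
\begin{equation}\label{expand}
\cE(U)=\tfrac12\cQ(U,U)+\int\cL_3(\cD U)+\int\cL_4(\cD U),
\end{equation}
where $\cL_3$ is a homogeneous cubic, $\cL_4(w)=O(|w|^4)$ is smooth, and neither depends on $\gamma$. The symmetric bilinear form $\cQ$ is given by
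\[
\cQ(U,U)=\int_{\R^2}(\gamma\eta^2+|\nabla\eta|^2)-\int_\Sigma\Am\nabla\chi\cdot\nabla\chi,
\]
with $\Am=\operatorname{diag}(\mu_1,\mu_1,b)$ in $\Sigma_-$ and $\Am=I$ in $\Sigma_+$.

Given $\eta\in H^1(\R^2)$, let $\chi_\eta$ minimise $\int_\Sigma\Am\nabla\chi\cdot\nabla\chi$ subject to the constraint, and write $\Theta\eta=(\eta,\chi_\eta)$. We use the unitary Fourier transform in $x$ and put $r=|k|$. Separation of variables yields
\begin{equation}\label{lift}
\hat\chi_\eta=P\,\frac{\cosh(mr(d+y))}{\cosh(mrd)}\,\hat\eta\quad(y<0),\qquad
\hat\chi_\eta=-P'\,\frac{\cosh(r(d-y))}{\cosh(rd)}\,\hat\eta\quad(y>0),
\end{equation}
where
\[
P=\frac{(\mu_1-1)\,m\coth(mrd)}{m\coth(mrd)+\mu_1\coth(rd)},\qquad P'=\mu_1-1-P.
\]
The minimum value is $\int\Lambda(r)|\hat\eta|^2\,\dd k$. Every $U$ has the form $\Theta\eta+(0,\varphi)$ with $[\varphi]=0$. The two summands are $\cQ$-orthogonal, so that
\begin{equation}\label{Qdiag}
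\cQ(U,U)=\int_{\R^2}(g(r)+\eps)|\hat\eta|^2\,\dd k-\int_\Sigma\Am\nabla\varphi\cdot\nabla\varphi .
\end{equation}

We now compute the cubic term. Introduce
\[
\cA=\{k\in\R^2:||k|-q|\le q/10\},\qquad \cX=\{u\in L^2(\R^2;\R):\operatorname{supp}\hat u\subset\cA\},
\]
and let $u\in\cX$, $\chi=\chi_u$, $\tilde\eta=\vartheta u$. The cubic part of $F_+$ vanishes, and that of $F_-$ is
\[
F_3(p)=\tfrac12\dot\mu_1p_3|p_{\mathrm h}|^2+\tfrac16(2\dot\mu_1+\ddot\mu_1)p_3^3.
\]
The remaining cubic terms in $-\cE$ are $\int_\Sigma\nabla\tilde\eta\cdot\mathbf v$, where
$\mathbf v=\frac12(\Am\nabla\chi\cdot\nabla\chi)(0,0,1)-\chi_y\Am\nabla\chi$. The field $\mathbf v$ is divergence-free in $\Sigma_\pm$ because $\Am\nabla\chi$ is. Hence
\[
-\int\cL_3(\cD\Theta u)=\int_{\Sigma_-}F_3(\nabla\chi)+\frac12\int_{\R^2}u\Big\{(\mu_1|\nabla_x\chi|^2-b\chi_y^2)\big|_{y=0-}-(|\nabla_x\chi|^2-\chi_y^2)\big|_{y=0+}\Big\}.
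\]
Inserting \eqref{lift} and symmetrising, we write the right-hand side as $\frac13T(u,u,u)$, where
\begin{equation}\label{T}
T(u_1,u_2,u_3)=\frac1{2\pi}\iint K(r_1,r_2,r_3)\,\hat u_1(k_1)\hat u_2(k_2)\hat u_3(k_3)\,\dd k_1\dd k_2,
\end{equation}
$k_3=-k_1-k_2$ and $r_j=|k_j|$. The kernel $K$ is real, smooth and symmetric. It depends only on the $r_j$ because $2k_1\cdot k_2=r_3^2-r_1^2-r_2^2$.

Define $\kappa=K(q,q,q)$. At $r_1=r_2=r_3=q$ each scalar product of horizontal gradients contributes the factor $q^2/2$. Performing the $y$-integration, we find that
\begin{equation}\label{kappa}
\begin{split}
\kappa={}&\tfrac34q^2\Big\{\mu_1P^2-P'^2+2(1-b^{-1})P'^2\tanh^2(qd)\Big\}\\
&+q^2P^3\Big\{\tfrac14\dot\mu_1(1-\varsigma^3)+\tfrac16m^2(2\dot\mu_1+\ddot\mu_1)(1-\varsigma)^2(1+2\varsigma)\Big\},
\end{split}
\end{equation}
where $\varsigma=\sech(mqd)$ and $P,P'$ are evaluated at $r=q$.

\subsection{Functional-analytic basis}

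Constants $C,c>0$ are independent of $\eps\in(0,1]$. We write $\|\cdot\|_p$ for the $L^p$ norm.

\begin{proposition}\label{disp}
The function $\Lambda(r)-r^2$ has a unique maximiser $q>0$, and $\gamma_0>0$, $g''(q)>0$. Consequently $g(r)$ is comparable to $(r-q)^2$ on $\cA$, and $g(r)\ge c(1+r^2)$ off $\cA$.
\end{proposition}

\begin{proof}
Put $t=r^2$. For $d<\infty$, the partial-fraction expansion of $\coth z/z$ shows that $h(t):=1/\Lambda=\sum_jw_j/(t+t_j)$, where $w_j>0$ and the $t_j\ge0$ are not all equal. The Cauchy--Schwarz inequality gives $2h'^2<hh''$, that is $\dd^2\Lambda/\dd t^2<0$. The same holds for $d=\infty$, when $\Lambda$ is a multiple of $\sqrt t$. The strictly concave function $\Lambda-t$ vanishes at $t=0$ and tends to $-\infty$, since $\Lambda=O(r)$. Its initial slope $d\mu_1(\mu_1-1)^2/(\mu_1+1)-1$ is positive by \eqref{hyp}. The assertions follow.
\end{proof}

For an integer $j\ge0$ let $\cH^j=H^j(\R^2)^3\times H^j(\Sigma)^6$. Let $\cY^j$ consist of the pairs $U=(\eta,\chi)$ for which $\chi$ is locally $H^1$ up to the boundary of $\Sigma_\pm$, $[\chi]=(\mu_1-1)\eta$ and $\cD U\in\cH^j$. We identify functions $\chi$ which differ by a constant, so that $\cY^j$ is a Hilbert space with norm $\|\cD U\|_{\cH^j}$. The functional $\cE$ is smooth on the part of $\cY^N$ where $\|\cD U\|_\infty$ is small, and
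\[
\dd\cE[U](V)=\cQ(U,V)+\int\cN(\cD U)\cdot\cD V,\qquad \cN=\nabla(\cL_3+\cL_4).
\]
This formula makes sense for all $V\in\cY^0$. If it vanishes for all such $V$, then $U$ yields a fully localised classical solution, because $N\ge4$.

Let $\cZ^j=\{U\in\cY^j:\hat\eta=0\text{ on }\cA\}$. Then $\cY^j=\Theta\cX\oplus\cZ^j$, and this decomposition is $\cQ$-orthogonal.

\begin{lemma}\label{linear}
For each $h\in\cH^N$ there is a unique $Z=\cS h\in\cZ^0$ with $\cQ(Z,V)=\int h\cdot\cD V$ for all $V\in\cZ^0$. It satisfies $\|\cS h\|_{\cY^N}\le C\|h\|_{\cH^N}$.
\end{lemma}

\begin{proof}
By \eqref{Qdiag} and Proposition \ref{disp}, $\cZ^0$ is the direct sum of two closed $\cQ$-orthogonal subspaces, on which $\cQ$ and $-\cQ$ respectively are uniformly coercive. The Lax--Milgram lemma gives existence, uniqueness and the bound in $\cY^0$. Horizontal translations preserve $\cZ^0$ and $\cQ$, so difference quotients give the same bound for $\partial_x^\alpha Z$, $|\alpha|\le N$. In particular $\eta$ is bounded in $H^{N+1}$.

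Testing with $(0,\varphi)$, $\varphi\in C_c^\infty(\Sigma_\pm)$, shows that $\nabla\cdot(\Am\nabla\chi+h')=0$ in $\Sigma_\pm$, where $h'$ is the last entry of $h$. This expresses $\chi_{yy}$ through $\Delta_x\chi$ and $\nabla\cdot h'$. Induction on the number of $y$-derivatives bounds $\nabla\chi$ in $H^N(\Sigma)$.
\end{proof}

Let $\cW$ be defined like $\cH^N$, with $W^{N,4}\cap W^{N,\infty}$ in place of $H^N$. Give $\cB=\cW+\cH^N$ the sum norm, and note that $\cB$ embeds in $L^4\cap L^\infty$.

\begin{lemma}\label{nonlinear}
(i) For $u\in\cX$ one has $\|\cD\Theta u\|_{\cW}\le C\|u\|_4$.

(ii) The map $w\mapsto\cN(w)$ is smooth, with bounded derivatives, from a ball about $0$ in $\cB$ into $\cH^N$. It vanishes at $0$ together with its first derivative.
\end{lemma}

\begin{proof}
(i) The symbols in \eqref{lift} are smooth near $\cA$. At height $y$, every derivative of $\cD\Theta u$ is therefore the convolution of $u$ with a function whose $L^1\cap L^{4/3}$ norm is $O(\ee^{-c|y|})$. Young's inequality gives the result.

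(ii) Since $\cN(w)=O(|w|^2)$, Taylor's formula reduces the assertion to the estimate
\[
\|\Phi(w)v_1\cdots v_j\|_{H^N}\le C\prod_i\|v_i\|_{\cB},\qquad j\ge2,
\]
for smooth $\Phi$ and small $\|w\|_{\cB}$. Split $w$ and the $v_i$ into their parts in $\cW$ and $\cH^N$. Each derivative of order at most $N$ is a sum of terms, each a bounded function times at least two derivatives of these parts, of total order at most $N$. If all factors come from $\cW$, place two in $L^4$ and the others in $L^\infty$. Otherwise place the factors from $\cW$ in $L^\infty$ and use the standard inequality $\|\prod\partial^{\alpha_i}z_i\|_2\le C\prod\|z_i\|_{H^N}$ for $\sum|\alpha_i|\le N$.
\end{proof}

\section{Variational reduction}\label{red}

\subsection{Reduction to band-limited functions}

We eliminate the component of $U$ in $\cZ^N$ and equip $\cX$ with the norm
\[
\tn{u}^2=\int_{\cA}(g(|k|)+\eps)|\hat u|^2\,\dd k.
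\]
For the solutions sought here, the bound $O(\|u\|_2^4)$ for the quartic remainder is too weak to make it a perturbation of the cubic term. We therefore carry out the reduction in $L^4$.

\begin{theorem}\label{reduction}
There is a constant $r_*>0$ such that, for each $\eps\in(0,1]$, there is a smooth $O(2)$-equivariant map $Z:\{u\in\cX:\|u\|_4<r_*\}\to\cZ^N$ with $\|Z(u)\|_{\cY^N}\le C\|u\|_4^2$, for which $J(u)=\cE(\Theta u+Z(u))$ has the following properties.
\begin{itemize}
\item[(i)] If $\dd J[u]=0$, then $\Theta u+Z(u)$ is a fully localised solution.
\item[(ii)] $J(u)=\frac12\tn{u}^2-\frac13T(u,u,u)+\cR(u)$, where
\[
|\dd^j\cR[u](v_1,\dots,v_j)|\le C\|u\|_4^{4-j}\|v_1\|_4\cdots\|v_j\|_4,\qquad j=0,1,2 .
\]
\item[(iii)] Fix $\eps$. If $u_i\rightharpoonup u$ in $\cX$, $\sup\|u_i\|_4<r_*$ and $\dd J[u_i]\to0$, then $\dd J[u]=0$.
\end{itemize}
\end{theorem}

Since $J$ is $O(2)$-invariant, its gradient at a function fixed by a subgroup of $O(2)$ is fixed by that subgroup. We may therefore look for critical points within a symmetry class.

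\subsection{Proof of the reduction theorem}

Put $w=\cD\Theta u$. By orthogonality and Lemma \ref{linear}, $\dd\cE[\Theta u+Z]$ vanishes on $\cZ^0$ if and only if
\begin{equation}\label{fix}
Z=-\cS\cN(w+\cD Z).
\end{equation}
By Lemmas \ref{linear} and \ref{nonlinear}(ii), the right-hand side is a contraction of a fixed small ball in $\cZ^N$ whenever $\|w\|_{\cW}$ is small. Its fixed point is a smooth function of $w\in\cW$, with derivatives bounded uniformly in $\eps$, and is $O(\|w\|_{\cW}^2)$. Together with Lemma \ref{nonlinear}(i) this defines $Z(u)$, and uniqueness gives equivariance. Since $\dd J[u](v)=\dd\cE[\Theta u+Z(u)](\Theta v)$, part (i) follows.

Writing $z=\cD Z$, we obtain the formula in (ii) from \eqref{expand}, with
\[
\cR=\tfrac12\cQ(Z,Z)+\int\big(\cL_3(w+z)-\cL_3(w)\big)+\int\cL_4(w+z).
\]
Each monomial in the middle term has one factor from $z$, which we estimate in $L^2$, and two further factors, which we estimate in $L^4$. The last term is a smooth function of $w+z\in L^4\cap L^\infty$. Thus $\cR$ is a smooth function of $w\in\cW$ with uniformly bounded derivatives, and it is $O(\|w\|_{\cW}^4)$. Its derivatives of order at most three therefore vanish at $w=0$. Taylor's formula and Lemma \ref{nonlinear}(i) give (ii).

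For (iii), pass to a subsequence with $Z(u_i)\rightharpoonup Z_*$ in $\cZ^N$. Put $U_i=\Theta u_i+Z(u_i)$ and $U_*=\Theta u+Z_*$. By Rellich's theorem $\cD U_i\to\cD U_*$ locally uniformly. The sequence $\cN(\cD U_i)$ is bounded in $L^2$, so it converges weakly to $\cN(\cD U_*)$. Hence $\dd\cE[U_*](V)=\lim\dd\cE[U_i](V)=0$ for all $V\in\cY^0$. In particular $Z_*$ solves \eqref{fix} in the small ball, so $Z_*=Z(u)$ and $\dd J[u]=0$. \qed

\section{Bifurcation of localised patterns}\label{bif}

Three wavevectors on the critical circle sum to zero only if they form an equilateral triangle. There are two ways of balancing the quadratic and cubic terms in $J$. If $\hat u$ is spread evenly round the circle, then $\tn{u}$ is of order $\delta^{3/2}$ and the limiting problem has a rank-one nonlinearity; this gives the spot. If $\hat u$ is concentrated within $O(\delta)$ of $6n$ points, then $\tn{u}$ is of order $\delta^2$ and the limiting problem is \eqref{amp}; this gives the patches. From now on $\delta$ is small, and constants may depend on $n$.

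\subsection{Resonant triads}

A triple $k_1,k_2,k_3\in\cA$ with sum zero is determined by $\mathbf r=(r_1,r_2,r_3)$, the argument $\theta$ of $k_3$ and an orientation. The arguments of $k_1,k_2$ differ from $\theta$ by smooth functions of $\mathbf r$, equal to $\pm2\pi/3,\mp2\pi/3$ at $(q,q,q)$. The cosine rule shows that, for each orientation,
\begin{equation}\label{polar}
\dd k_1\dd k_2=\frac{r_1r_2r_3}{2\triangle(\mathbf r)}\,\dd\mathbf r\,\dd\theta,
\end{equation}
where $\triangle$ is the area of the triangle with sides $r_j$. This Jacobian is smooth and bounded for $|r_j-q|\le q/10$, and equals $2q/\sqrt3$ at $(q,q,q)$.

\begin{lemma}\label{triad}
For $u,u_j\in\cX$ one has
\begin{gather}
\|u\|_2\le C\delta^{-1}\tn{u},\qquad \|u\|_4\le C\delta^{-3/4}\tn{u},\label{L4}\\
|T(u_1,u_2,u_3)|\le C\delta^{-2}\tn{u_1}\,\tn{u_2}\,\tn{u_3},\label{T1}\\
|T(u_1,u_2,u_3)|\le C\delta^{-1}\tn{u_1}\,\tn{u_2}\int\sup_\theta|\hat u_3(r,\theta)|\,\dd r.\label{T2}
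\end{gather}
The part of \eqref{T} where $\max(|r_1-q|,|r_2-q|)>L\delta$ satisfies \eqref{T1} with an extra factor $L^{-1/2}$.
\end{lemma}

\begin{proof}
Proposition \ref{disp} gives
\begin{equation}\label{weight}
\int_{L\delta\le|r-q|\le q/10}\frac{\dd r}{g(r)+\eps}\le\frac{C}{(1+L)\delta},\qquad L\ge0.
\end{equation}
By the Cauchy--Schwarz inequality it follows that
\begin{equation}\label{L1}
\int\|\hat u(r,\cdot)\|_{L^2(\dd\theta)}\,\dd r\le C\delta^{-1/2}\tn{u},
\end{equation}
and hence $\|u\|_\infty\le C\delta^{-1/2}\tn{u}$. The first bound in \eqref{L4} is immediate, and the second follows by interpolation. Next,
\[
|T(u_1,u_2,u_3)|^2\le C\tn{u_1}^2\tn{u_2}^2\iint\frac{|\hat u_3(k_3)|^2\,\dd k_1\dd k_2}{(g(r_1)+\eps)(g(r_2)+\eps)} ,
\]
where all $k_j$ lie in $\cA$. By \eqref{polar} and \eqref{weight} the integral is at most $C\delta^{-2}\|u_3\|_2^2$, and a factor $L^{-1}$ is gained on the restricted region. This proves \eqref{T1} and the last assertion. For \eqref{T2}, use \eqref{polar}, the Cauchy--Schwarz inequality in $\theta$, and \eqref{L1}.
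\end{proof}

In both scalings we put $r=q+\delta s$ and use the weights
\[
\omega_\delta(s)=\Big(\frac{q\,\eps}{r\,(g(r)+\eps)}\Big)^{1/2}\mathbf 1_{\{|s|\le q/(10\delta)\}},\qquad \omega_0(s)=(1+s^2)^{-1/2}.
\]
Note that $\omega_\delta\le C\omega_0$, and $\omega_\delta\to\omega_0$ locally uniformly. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product in scaled variables.

\subsection{Spots}

\begin{proof}[Proof of Theorem \ref{main}(i)]
A radial function $u\in\cX$ is given by $u(x)=\int\hat u(r)J_0(r|x|)r\,\dd r$. By \eqref{L1} and the decay of $J_0$,
\[
|u(x)|\le C(1+|x|)^{-1/2}\delta^{-1/2}\tn{u}.
\]
Integrate the fourth power of this bound over $|x|<1/\delta$. On $|x|>1/\delta$ use $u^4\le C\tn{u}^2u^2$ and \eqref{L4}. The result is
\begin{equation}\label{radL4}
\|u\|_4^4\le C\delta^{-2}|\log\delta|\,\tn{u}^4 .
\end{equation}

For $f\in L^2(\R)$ set
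\[
\hat u(r)=c_*\omega_\delta(s)f(s),\qquad c_*=\frac{\sqrt3\,\ell^2}{2\pi\kappa},\qquad \lambda=2\pi q\,c_*^2\,\eps\delta .
\]
Then $\tn{u}^2=\lambda\|f\|^2$ when $f$ is supported in $|s|\le q/(10\delta)$. By \eqref{polar}, $\lambda^{-1}T$ is the trilinear form in $f$ with kernel
\[
\frac{2c_*^3\delta^3}{\lambda}\,K(\mathbf r)\,\frac{r_1r_2r_3}{2\triangle(\mathbf r)}\prod_{j=1}^3\omega_\delta(s_j).
\]
By dominated convergence this kernel tends to $\pi^{-2}\prod_j\omega_0(s_j)$ in $L^2(\R^3)$. By \eqref{radL4} and Theorem \ref{reduction}(ii), $\lambda^{-1}\cR$ is $O(\delta|\log\delta|)$ in $C^2$ on bounded sets.

The equation $\dd J[u]=0$ thus has the form $f=\Psi_\delta(f)$ in $L^2(\R)$, where $\Psi_\delta(f)$ is supported in $|s|\le q/(10\delta)$ and $\Psi_\delta$ converges in $C^1$ on bounded sets to
\[
\Psi_0(f)=\pi^{-2}\langle\omega_0,f\rangle^2\omega_0 .
\]
Since $\|\omega_0\|^2=\pi$, the function $\omega_0$ is a fixed point of $\Psi_0$. The operator $I-\dd\Psi_0[\omega_0]=I-2\pi^{-1}\langle\omega_0,\cdot\rangle\omega_0$ is a reflection, hence invertible. The implicit-function theorem gives fixed points $f_\delta\to\omega_0$.

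It follows that $\omega_\delta f_\delta\to\omega_0^2$ in $L^1(\R)$. Because $J_0$ is continuous and vanishes at infinity, $J_0(r|x|)\to J_0(q|x|)$ uniformly in $x$ as $r\to q$. Therefore
\[
u(x)=\pi qc_*\delta J_0(q|x|)+o(\delta)
\]
uniformly in $x$. Finally $\|Z(u)\|_{\cY^N}=O(\delta^2|\log\delta|^{1/2})$, and $\pi qc_*\delta=\sqrt3\,q\ell\eps^{1/2}/(2\kappa)$.
\end{proof}

\subsection{The amplitude equation}

Write $\xi=(s,t)$ and $E=L^2(\R^2;\R)$, and let $\Ee\subset E$ be the subspace of functions even in $t$. Put
\[
\Omega_\delta=\Big\{|s|\le\frac{q}{10\delta},\ |t|\le\frac{\pi q}{6n\delta}\Big\},\qquad E_\delta=\{f\in\Ee:f=0\text{ off }\Omega_\delta\}.
\]
A function $u\in\cX$ is $D_{6n}$-invariant exactly when $\hat u$ is real and $D_{6n}$-invariant. Such functions correspond bijectively to $f\in E_\delta$ through
\begin{equation}\label{scale}
\hat u(k)=\frac{\ell^2}{2\kappa}\,\omega_\delta(s)f(s,t),\qquad k=(q+\delta s)\Big(\cos\frac{\delta t}q,\sin\frac{\delta t}q\Big),\quad (s,t)\in\Omega_\delta .
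\end{equation}
Since $\dd k=(r/q)\delta^2\dd\xi$, we have $\tn{u}^2=\lambda\|f\|^2$, where now $\lambda=3n\ell^2\eps^2/(2\kappa^2)$. Thus
\begin{equation}\label{Idelta}
I_\delta(f):=\lambda^{-1}J(u)=\tfrac12\|f\|^2-\tfrac13T_\delta(f)+\cR_\delta(f).
\end{equation}
Here $T_\delta(f_1,f_2,f_3)=\lambda^{-1}T(u_1,u_2,u_3)$ and $T_\delta(f)=T_\delta(f,f,f)$. We extend $T_\delta$ to $\Ee$ by first restricting its arguments to $\Omega_\delta$. By \eqref{L4}, $\|u\|_4\le C\delta^{5/4}\|f\|$, so that
\begin{equation}\label{Rdelta}
\cR_\delta=O(\delta)\quad\text{in $C^2$ on bounded subsets of }E_\delta .
\end{equation}

Let $\Rot=\Rot_{2\pi/3}$, so that $I+\Rot+\Rot^2=0$. With $a_j=\omega_0f_j$, define a symmetric trilinear form on $E$ by
\[
T_0(f_1,f_2,f_3)=\frac1{4\pi}\sum_\pm\iint a_1(\xi_1)a_2(\xi_2)a_3(\xi_3)\,\dd\xi_1\dd\xi_2,\qquad
\xi_3=-\Rot^{\pm1}\xi_1-\Rot^{\mp1}\xi_2 .
\]
The relation between the $\xi_j=(s_j,t_j)$ is equivalent to
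\begin{equation}\label{rel}
\pm\sqrt3\,(t_1-t_2)=2s_3-s_1-s_2\quad\text{and its cyclic permutations.}
\end{equation}
The form $T_0$ is invariant under translation and reflection in $t$.

For $\delta\ge0$ define $B_\delta$ by $\langle B_\delta(f_1,f_2),f_3\rangle=T_\delta(f_1,f_2,f_3)$. With $a=\omega_0f$ one has
\begin{equation}\label{B0}
B_0(f,f)=\frac{\omega_0}{2\pi}\,(a\circ\Rot_{\pi/3})*(a\circ\Rot_{-\pi/3}).
\end{equation}
Setting $\hat A=a$, we see that $f=B_0(f,f)$ is equation \eqref{amp} and that $\|f\|^2=\int(|A|^2+|A_{X_1}|^2)$. The condition $f\in\Ee$ expresses the two symmetries in the definition of a ground state.

In the next lemma all functions lie in $\Ee$ if $\delta>0$ and in $E$ if $\delta=0$.

\begin{lemma}\label{limit}
The following hold for small $\delta\ge0$.
\begin{itemize}
\item[(i)] $|T_\delta(f_1,f_2,f_3)|\le C_0\|f_1\|\|f_2\|\|f_3\|$. The part of the integral where some $|s_j|>L$ is bounded by $CL^{-1/2}\|f_1\|\|f_2\|\|f_3\|$.
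\item[(ii)] $\int_{|s|>L}|\omega_\delta B_\delta(f_1,f_2)|\,\dd\xi\le C(1+L)^{-1}\|f_1\|\|f_2\|$ for $L\ge0$.
\item[(iii)] If $\delta_i\to0$ (possibly $\delta_i\equiv0$), $f_1^i\rightharpoonup f_1$, $f_2^i\rightharpoonup f_2$ and $f_3^i\to f_3$, then
$T_{\delta_i}(f_1^i,f_2^i,f_3^i)\to T_0(f_1,f_2,f_3)$.
\end{itemize}
In particular, if $f_i\rightharpoonup f$, then
\begin{equation}\label{split}
T_{\delta_i}(f_i)=T_0(f)+T_{\delta_i}(f_i-f)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
For $\delta>0$, part (i) follows from \eqref{T1} and the tail estimate, since $\lambda$ is a multiple of $\delta^4$. Part (ii) follows by applying \eqref{T2} with $f_3=\omega_\delta h$, where $|h|\le\mathbf 1_{\{|s|>L\}}$; in this case $\int\sup_\theta|\hat u_3|\,\dd r\le C\delta/(1+L)$. For $\delta=0$, \eqref{rel} shows that $(s_1,s_2,s_3,t_3)$ are linear coordinates on the domain of integration, and that $t_1-t_3$, $t_2-t_3$ depend only on the $s_j$. The proof of Lemma \ref{triad} applies with these coordinates in place of $(\mathbf r,\theta)$.

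To prove (iii) we may, by (i), take $f_3^i=f_3$ continuous with compact support and restrict the integral to $|s_1|,|s_2|\le L$. Suppose $\delta>0$. By rotational symmetry the integral \eqref{T} is $6n$ times its part with $k_3$ in the sector \eqref{scale}. There $k_3=qe_0+O(\delta)$, and $r_1,r_2=q+O(\delta)$. Hence $(k_1,k_2)$ lies within $O(\delta)$ of $(q\Rot^{\pm1}e_0,q\Rot^{\mp1}e_0)$ for one choice of sign.

Let $\xi_1,\xi_2$ be the coordinates \eqref{scale} of $\Rot^{\mp1}k_1$ and $\Rot^{\pm1}k_2$. They range over a fixed bounded set, and the coordinates of $k_3$ are $-\Rot^{\pm1}\xi_1-\Rot^{\mp1}\xi_2+O(\delta)$. Moreover $K=\kappa+O(\delta)$, $\dd k_1\dd k_2=\delta^4(1+O(\delta))\,\dd\xi_1\dd\xi_2$, and
\[
\frac{6n}{\lambda}\cdot\frac{\kappa}{2\pi}\Big(\frac{\ell^2}{2\kappa}\Big)^3\delta^4=\frac1{4\pi}.
\]
The restricted form is therefore $\iint\mathsf k_\delta(\xi_1,\xi_2)f_1^i(\xi_1)f_2^i(\xi_2)\,\dd\xi_1\dd\xi_2$, where $\mathsf k_\delta$ converges in $L^2(\R^4)$ to the corresponding compactly supported kernel for $T_0$. Since $f_1^i\otimes f_2^i\rightharpoonup f_1\otimes f_2$, part (iii) follows. If $\delta_i\equiv0$ only this last step is needed.

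Finally, \eqref{split} follows by expanding $T_{\delta_i}(f+(f_i-f))$ and applying (iii).
\end{proof}

Define
\[
S=\sup\{T_0(f):f\in\Ee,\ \|f\|=1\},\qquad S_*=\sup\{T_0(f):f\in E,\ \|f\|=1\},
\]
so that $0<S\le S_*\le C_0$. Let $\cK$ be the set of maximisers for $S$.

\begin{proposition}\label{ground}
The set $\cK$ is non-empty and compact, and its members are positive functions.
\end{proposition}

\begin{proof}
Since $T_0(|f|)\ge T_0(f)$, both suprema have non-negative maximising sequences.

\emph{Step 1. A non-negative maximising sequence $f_i$ for $S$ or $S_*$ has a subsequence with $f_i(s,t+\tau_i)\rightharpoonup h\ne0$ for suitable $\tau_i\in\R$.}
By Lemma \ref{limit}(i) we can choose $L$ so that the region $|s_1|,|s_2|,|s_3|\le L$ contributes at least $S/2$ to $T_0(f_i)$ for large $i$. In this region the $t_j$ differ by at most $3L$, by \eqref{rel}. If $t_3\in[lL,(l+1)L]$ with $l\in\mathbb Z$, all three points $\xi_j$ therefore lie in $Q_l=[-L,L]\times[(l-4)L,(l+4)L]$. Young's inequality gives
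\[
\frac S2\le C\sum_l\|f_i\|_{L^1(Q_l)}\|f_i\|_{L^2(Q_l)}^2\le C\sup_l\int_{Q_l}f_i .
\]
Take $\tau_i=lL$ for a nearly optimal $l$. The weak limit then has positive integral over $Q_0$.

\emph{Step 2. A maximising sequence with a nonzero weak limit $f$ converges strongly.}
Indeed \eqref{split} gives $1\le\|f\|^3+(1-\|f\|^2)^{3/2}$, which forces $\|f\|=1$. By Step 1 and translation invariance, $S_*$ is attained.

\emph{Step 3. Every maximiser $f$ for $S$ or $S_*$ is positive.}
The function $|f|$ is also a maximiser. Since $B_0(f,f)$ is even when $f$ is, both functions satisfy $B_0(f,f)=S_\circ f$, where $S_\circ$ is the relevant supremum. They are continuous by \eqref{B0}, because the convolution of two $L^2$ functions is continuous. Now use \eqref{B0} for $|f|$, noting that $\Rot_{\pi/3}+\Rot_{-\pi/3}=I$. If $|f|>0$ on an open disc, then $|f|>0$ on the concentric disc of twice the radius. Hence $f$ never vanishes. It is positive because $T_0(f)>0$.

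\emph{Step 4. $S>S_*/\sqrt2$.}
Let $h$ maximise $S_*$, put $\check h(s,t)=h(s,-t)$, and note that $p:=\langle h,\check h\rangle\in(0,1]$ by Step 3. The Euler--Lagrange equations for $h$ and $\check h$ give $T_0(h+\check h)=2S_*(1+3p)$, while $\|h+\check h\|^2=2(1+p)$. Therefore
\[
S\ge\frac{S_*}{\sqrt2}\,\frac{1+3p}{(1+p)^{3/2}}>\frac{S_*}{\sqrt2}.
\]

\emph{Step 5. Every non-negative maximising sequence $f_i$ for $S$ has a convergent subsequence.}
Take $\tau_i$ and $h$ from Step 1. If $\tau_i$ has a bounded subsequence, Step 2 applies. Otherwise $|\tau_i|\to\infty$, and we put
\[
w_i(s,t)=f_i(s,t)-h(s,t-\tau_i)-h(s,-t-\tau_i).
\]
Then $w_i\in\Ee$ and $w_i(s,t\pm\tau_i)\rightharpoonup0$, so $\|w_i\|^2\to1-2\|h\|^2$. Applying \eqref{split} after translating by $\tau_i$, and again after translating by $-\tau_i$, gives $T_0(f_i)=2T_0(h)+T_0(w_i)+o(1)$. By Step 4,
\[
S\le2S_*\|h\|^3+S(1-2\|h\|^2)^{3/2}<S\big\{(2\|h\|^2)^{3/2}+(1-2\|h\|^2)^{3/2}\big\}\le S,
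\]
a contradiction.

Step 5 shows that $\cK$ is non-empty. Together with Step 3 it shows that $\cK$ is compact.
\end{proof}

Any nonzero solution $f\in\Ee$ of $f=B_0(f,f)$ satisfies $\|f\|^2=T_0(f)\le S\|f\|^3$, with equality exactly when $f/\|f\|\in\cK$. The ground states therefore correspond to the compact set $\cG=S^{-1}\cK$. By Lemma \ref{limit}(ii), the map $f\mapsto\hat A=\omega_0B_0(f,f)$ is continuous from $\cG$ to $L^1(\R^2)$, and $\hat A>0$. This proves the properties of ground states stated before Theorem \ref{main}.

\subsection{Patches}

\begin{proposition}\label{persist}
For each small $\delta>0$ the functional $I_\delta$ has a critical point $f_\delta\in E_\delta$, and $\dist(f_\delta,\cG)\to0$ as $\delta\to0$.
\end{proposition}

\begin{proof}
Put $\varrho=S/(12C_0)$ and
\[
\cV_\delta=\{v\in E_\delta:\|v\|=1,\ \dist(v,\cK)\le\varrho\}.
\]
We first show that
\begin{equation}\label{barrier}
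\delta_i\to0,\quad v_i\in\cV_{\delta_i},\quad \liminf T_{\delta_i}(v_i)\ge S\qquad\Longrightarrow\qquad \dist(v_i,\cK)\to0 .
\end{equation}
Passing to a subsequence, suppose that $v_i\rightharpoonup v$ and that nearest points of $\cK$ converge to $v'$. The identity $\|v_i-v'\|^2=\|v_i-v\|^2+\|v-v'\|^2+o(1)$ shows that $\limsup\|v_i-v\|\le\varrho$. Also $\|v_i-v\|^2\to1-\|v\|^2$. By \eqref{split},
\[
S\le S\|v\|^3+C_0\varrho\,(1-\|v\|^2)\le S\|v\|^2+\tfrac1{12}S(1-\|v\|^2).
\]
Hence $\|v\|=1$ and $v_i\to v$. Lemma \ref{limit}(iii) gives $v\in\cK$, which proves \eqref{barrier}.

By compactness $T_\delta\to S$ uniformly on $\cK$. For small $\delta$ and $v\in\cV_\delta$ we thus have
\[
\tfrac12S\le S-3C_0\varrho-o(1)\le T_\delta(v)\le C_0 .
\]
By \eqref{Idelta} and \eqref{Rdelta}, the function $\tau\mapsto I_\delta(\tau v)$ has exactly one critical point $\tau_\delta(v)$ in $[1/(2C_0),3/S]$. It is nondegenerate and equals $T_\delta(v)^{-1}+O(\delta)$. The function
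\[
\Phi_\delta(v)=I_\delta(\tau_\delta(v)v)=\tfrac16T_\delta(v)^{-2}+O(\delta)
\]
is therefore of class $C^1$ near $\cV_\delta$ in the unit sphere of $E_\delta$.

Restricting a member of $\cK$ to $\Omega_\delta$ and normalising it, we find that $\inf_{\cV_\delta}\Phi_\delta\le\frac16S^{-2}+o(1)$. By \eqref{barrier} there are numbers $\varrho_\delta\to0$ such that
\[
v\in\cV_\delta,\quad \Phi_\delta(v)\le\inf_{\cV_\delta}\Phi_\delta+\delta\qquad\Longrightarrow\qquad \dist(v,\cK)\le\varrho_\delta .
\]

Now fix a small $\delta$, so that $\varrho_\delta<\varrho$. Ekeland's principle \cite{Ek} gives a minimising sequence $v_i\in\cV_\delta$ with $\Phi_\delta(v)\ge\Phi_\delta(v_i)-\|v-v_i\|/i$ for all $v\in\cV_\delta$. For large $i$ the point $v_i$ is interior to $\cV_\delta$ in the sphere, so the tangential derivative of $\Phi_\delta$ at $v_i$ tends to zero. Put $f_i=\tau_\delta(v_i)v_i$. We have
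\[
\dd I_\delta[f_i](v_i)=0,\qquad \tau_\delta(v_i)\,\dd I_\delta[f_i](w)=\dd\Phi_\delta[v_i](w)\quad\text{for }w\perp v_i,
\]
so that $\dd I_\delta[f_i]\to0$. By Theorem \ref{reduction}(iii), a weak subsequential limit $f_\delta$ of $f_i$ is a critical point.

Finally, $\limsup_i\dist(f_i,\cG)$ tends to zero with $\delta$. The distance to a compact set is weakly sequentially lower semicontinuous, so $\dist(f_\delta,\cG)\to0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
Let $u$ correspond to $f_\delta$ through \eqref{scale}. Then $\Theta u+Z(u)$ is a $D_{6n}$-invariant fully localised solution. Its surface satisfies $\hat\eta=\hat u$ on $\cA$ and
\[
\|\eta-u\|_\infty\le C\|u\|_4^2=O(\delta^{5/2})=o(\eps).
\]
Let $A_\eps$ correspond to a point of $\cG$ nearest to $f_\delta$. By compactness it suffices to prove the asymptotic formula along a sequence $\delta\to0$ with $f_\delta\to f\in\cG$. Put $a=\omega_0f$, so that $\hat A_\eps\to a$ in $L^1$.

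We claim that $\omega_\delta f_\delta\to a$ in $L^1(\R^2)$. Convergence on bounded sets is clear, so only the tails need control. We have
\[
f_\delta=B_\delta(f_\delta,f_\delta)-\nabla\cR_\delta(f_\delta),\qquad
\|\omega_\delta\nabla\cR_\delta(f_\delta)\|_1\le C\delta\|\omega_\delta\|_{L^2(\Omega_\delta)}=O(\delta^{1/2}).
\]
Choose $\varphi\in\Ee$ with compact support and $\|f-\varphi\|\le1$. Lemma \ref{limit}(ii) gives
\[
\limsup_{\delta\to0}\|\omega_\delta f_\delta-\omega_\delta B_\delta(\varphi,\varphi)\|_1\le C\|f-\varphi\|,
\]
and shows that $\omega_\delta B_\delta(\varphi,\varphi)$ has $L^1$ norm $O(1/L)$ on $|s|>L$.

In $|s|\le L$ the support of $B_\delta(\varphi,\varphi)$ is bounded uniformly in $\delta$. Indeed, in any contributing triad $k_1$ and $k_2$ lie within $O(\delta)$ of the points $qe_j$, and all three radii are $q+O(\delta)$. The argument of $k_3$ therefore differs from that of $k_1$ by $\pm2\pi/3+O(\delta)$, and so lies within $O(\delta)$ of some $\theta_j$. Since $\|f-\varphi\|$ and $1/L$ may be arbitrarily small, the claim follows.

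On bounded sets the coordinates in \eqref{scale} satisfy $\xi=(k-qe_0)/\delta+O(\delta)$. Approximating $a$ in $L^1$ by continuous functions with compact support, we conclude that
\[
\int_{\R^2}\Big|\hat u(k)-\frac{\ell^2}{2\kappa}\sum_{j=0}^{6n-1}\hat A_\eps\Big(\frac{\Rot_{-\theta_j}k-qe_0}{\delta}\Big)\Big|\,\dd k=o(\delta^2).
\]
Fourier inversion gives the formula in part (ii), because $\ell^2\delta^2=\eps$.

If $\eta$ were axisymmetric about some point, then $|f_\delta|$ would be independent of $t$ in $\Omega_\delta$. This is impossible for small $\delta$, since $\dist(f_\delta,\cG)\to0$. Lastly, the quantity $\int_{\cA}(g+\eps)|\hat\eta|^2\,\dd k$ is invariant under Euclidean motions. It is of exact order $\eps^{3/2}$ for the spot, and equals
\[
\frac{3n\ell^2}{2\kappa^2S^2}\,\eps^2(1+o(1))
\]
for the $n$th patch, where $S$ does not depend on $n$. Any fixed finite number of these solutions are therefore distinct for small $\eps$.
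\end{proof}

\subsection{Special cases}

The quantities $q$, $m$, $P$ and $P'$ do not depend on $\ddot\mu_1$. Hence \eqref{kappa} is a strictly increasing affine function of $\ddot\mu_1$, and vanishes for exactly one value of it. The formula simplifies in two cases.

\medskip\noindent\emph{(i) Linear magnetisation law.} For constant $\mu>1$,
\[
\kappa=\frac{3q^2\mu(\mu-1)^3}{4(\mu+1)^2}\,\big(2\tanh^2(qd)-1\big).
\]
The patterns have a central peak if $qd>\log(1+\sqrt2)$ and a central trough if $qd<\log(1+\sqrt2)$. This agrees with the formal prediction of Hill, Lloyd \& Turner \cite{HLT} for their `spot A', whose existence is established by Theorem \ref{main}(i).

\medskip\noindent\emph{(ii) Infinite depth.} Here $q=\mu_1(\mu_1-1)^2/(2(m+\mu_1))$, $\gamma_0=q^2$, $\ell=1$ and
\[
\kappa=q^2P^2\Big\{\tfrac34\mu_1(b-1)+P\big(\tfrac14\dot\mu_1+\tfrac16m^2(2\dot\mu_1+\ddot\mu_1)\big)\Big\},\qquad P=\frac{\mu_1-1}{1+\sqrt{\mu_1b}}.
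\]
For the Langevin law $\mu(s)=1+3\chi_0(\zeta s)^{-1}(\coth\zeta s-(\zeta s)^{-1})$, this expression is analytic in $(\chi_0,\zeta)\in(0,\infty)^2$. It is positive for small $\zeta$ by case (i), so it is nonzero outside a closed set of measure zero.

\medskip
The ferrofluid equations enter the preceding existence proofs only through Proposition \ref{disp}, formula \eqref{T} and Theorem \ref{reduction}. This gives the following consequence.

\begin{corollary}\label{SHcor}
Let $\nu\ne0$. The conclusions of Theorem \ref{main} hold for \eqref{SH}, with $U$ in place of $\eta$ and $q=1$, $\ell=2$, $\kappa=\nu$. In particular, \eqref{SH} has a $D_6$-invariant hexagon patch for every sufficiently small $\eps>0$.
\end{corollary}

\begin{proof}
The energy is $\int\{\frac12((1+\Delta)U)^2+\frac\eps2U^2-\frac\nu3U^3+\frac14U^4\}$, so that $g(r)=(1-r^2)^2$ and $K\equiv\nu$. Take $\cY^j=H^{j+2}(\R^2)$ and $\cH^j=H^j(\R^2)$, and let $\Theta$ and $\cD$ be the inclusion maps. Lemma \ref{linear} holds with $\cS$ the Fourier multiplier $\mathbf 1_{\R^2\setminus\cA}/(g+\eps)$. The proofs of Lemma \ref{nonlinear} and Theorem \ref{reduction}, and all subsequent arguments, then apply unchanged.
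\end{proof}

The spot in Corollary \ref{SHcor} has height asymptotic to $\sqrt{3\eps}/\nu$, in agreement with the result of Lloyd \& Sandstede \cite{LS}.

\end{document}
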